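\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[hidelinks]{hyperref}

\title{Property (T) subalgebras in ultraproducts of factors with the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{examp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ovt}{\,\overline{\otimes}\,}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\up}{\prod_{\iota\to\mathcal U}}

\begin{document}

\begin{abstract}
We show that every property (T) von Neumann subalgebra of an ultraproduct of II$_1$ factors with the Haagerup property lies in an ultraproduct of finite-dimensional subfactors. This proves a conjecture of Peterson, who had established it for free group factors when the subalgebra and its relative commutant are factors. As a consequence, a II$_1$ factor with the Haagerup property is neither pseudomatricial nor elementarily equivalent to a property (T) factor, and some separable II$_1$ factor embeds into no ultraproduct of algebras with the Haagerup property.
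\end{abstract}

\maketitle

\section{Introduction}

A II$_1$ factor with the Haagerup property \cite{Ch83, Jo02} contains no II$_1$ subfactor with property (T) \cite{CoJo85}, because compact maps cannot converge uniformly to the identity on such a subfactor. This obstruction disappears in an ultrapower. For instance, $L(\SL_3(\mathbb Z))$ embeds into an ultraproduct of matrix algebras, and hence into the ultrapower of any II$_1$ factor.

Peterson conjectured that for factors with the Haagerup property this is the only way such embeddings arise; see \cite[Problem 1.1]{AIM}, \cite[Problem 12]{KE25} and \cite[Section 1]{Pe26}. The analogous statement for discrete groups follows from Shalom's theorem that every Kazhdan group is a quotient of a finitely presented Kazhdan group \cite{Sh00}.

The closest earlier result is \cite[Theorem 1.3]{Pe26}. It states that a property (T) subfactor $M\subset (L\mathbb F_n)^{\cU}$ lies in an ultraproduct of matrix subalgebras, provided that $M'\cap (L\mathbb F_n)^{\cU}$ is a factor. Under the same proviso, Peterson also treats finite tensor products of factors with a weakly coarse malleable deformation. Here we prove the conjecture in full. Throughout, $\cU$ is a countably incomplete ultrafilter, such as a nonprincipal ultrafilter on $\mathbb N$.

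\begin{thm}\label{thm:main}
Let $N_\iota$ be II$_1$ factors with the Haagerup property, and let $M\subset\up N_\iota$ be a von Neumann subalgebra with property (T). Then there are finite-dimensional subfactors $A_\iota\subset N_\iota$ such that
\[
M\subset\up A_\iota .
\]
\end{thm}

Neither $M$ nor its relative commutant is assumed to be a factor, so the theorem is new even for $N_\iota=L\mathbb F_2$. Following \cite{Pe26}, we call $M$ \emph{matricially approximable} when the conclusion holds. Theorem~\ref{thm:main} follows from a characterization that is valid in arbitrary II$_1$ factors.

\begin{thm}\label{thm:char}
Let $N_\iota$ be II$_1$ factors and let $M\subset\up N_\iota$ have property (T). The following conditions are equivalent.
\begin{enumerate}
\item $M$ is matricially approximable.
\item There are subunital, subtracial, completely positive maps $\phi_\iota:N_\iota\to N_\iota$, each compact on $L^2N_\iota$, such that $(\phi_\iota)^{\cU}(x)=x$ for all $x\in M$.
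\end{enumerate}
\end{thm}

Our first application extends \cite[Theorems 1.1 and 1.2]{Pe26} from free group factors to all factors with the Haagerup property. Recall that a II$_1$ factor is pseudomatricial if it is elementarily equivalent to an ultraproduct of matrix algebras. The last assertion below answers \cite[Problem 11]{KE25}.

\begin{cor}\label{cor:ee}
Let $N$ be a II$_1$ factor with the Haagerup property. Then $N$ is not elementarily equivalent to a property (T) factor, and $N$ is not pseudomatricial. If $N$ is nonamenable, then it has no existential embedding into a property (T) factor.
\end{cor}

One may weaken the Connes Embedding Problem by allowing ultraproducts of arbitrary algebras with the Haagerup property as targets. For property (T) algebras this makes no difference, and so the negative solution in \cite{JNVWY20} extends to the weaker problem.

\begin{cor}\label{cor:cep}
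A property (T) von Neumann algebra that embeds into an ultraproduct of tracial von Neumann algebras with the Haagerup property is Connes embeddable. Consequently, there is a separable II$_1$ factor that embeds into no such ultraproduct. In particular, no II$_1$ factor with the Haagerup property is locally universal or existentially closed.
\end{cor}

Alekseev, Liu and Thom \cite{ALT26} recently proved that in a matrix ultraproduct the commutant of a tuple with spectral gap is an ultraproduct of subalgebras. Combining their theorem with ours gives the following.

\begin{cor}\label{cor:internal}
Let $\cU$ be a nonprincipal ultrafilter on $\mathbb N$, and let $N_\iota$ be II$_1$ factors with the Haagerup property. Suppose $M\subset\up N_\iota$ is a property (T) factor, or is generated by a unitary representation of a Kazhdan group. Then there are finite-dimensional subalgebras $B_\iota\subset N_\iota$ with
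\[
M\subset\up B_\iota
\qquad\text{and}\qquad
M'\cap\up N_\iota=\up(B_\iota'\cap N_\iota).
\]
\end{cor}

As in \cite{Pe26}, we look for $M$-central vectors in the ultraproduct of the coarse bimodules, and then use the work of Connes \cite{Co76} and Haagerup \cite{Ha85} to produce matrix algebras. Peterson finds these vectors by a connectedness argument in the automorphism group. That argument really needs a factorial relative commutant, as Example~\ref{ex:malleable} shows. We replace it with two steps.

On the rigidity side, property (T) gives averaging operators on $N_\iota$-bimodules that are almost idempotent, but only when tested on subtracial vectors. The resulting error cannot be controlled through an unbounded number of iterations. We show that a cut-down by a contraction of almost full trace makes these operators almost idempotent \emph{in operator norm}, on all bimodules at once (Theorem~\ref{thm:gap}). Discarding a small part to obtain estimates at all scales is an idea from Kun's work on sofic approximations \cite{Ku16}, and it was carried out for matrices in \cite{ALT26}. Those arguments select pieces of minimal size, which need not exist in a II$_1$ factor. Our contraction comes instead from a variational problem.

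On the deformation side, we write a compact completely positive map as an operator of small norm plus a Hilbert--Schmidt operator. We then repeatedly square, average and renormalize the map. Squaring, which plays the role of Popa's doubling argument for malleable deformations \cite{Po07}, keeps the first summand small. If the coarse bimodule has a spectral gap, averaging contracts the second summand. Almost idempotence keeps the norm of the map close to $1$, and this is a contradiction (Proposition~\ref{prop:compact}).

Theorem~\ref{thm:main} does not apply to the examples in \cite{Pe26} that lack the Haagerup property, such as $L(\mathbb Z^2\rtimes\SL_2(\mathbb Z))$. We do not know whether its conclusion holds whenever no corner of any $N_\iota$ contains a diffuse property (T) subalgebra.

\section{Preliminaries}

Limits in $\iota$ are taken along $\cU$, and we write $\cN=\up N_\iota$. Since $\cU$ is countably incomplete, there are families of positive numbers that tend to $0$. Embeddings preserve the trace, and all bimodules are normal Hilbert bimodules.

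\subsection{Bimodules and completely positive maps}

Let $(N,\tau)$ be a tracial von Neumann algebra. On an $N$-bimodule we write $L_x\xi=x\xi$ and $R_x\xi=\xi x$. The left and right \emph{densities} $\rho_\xi,\rho'_\xi\in L^1(N)_+$ of a vector $\xi$ are defined by
\[
\langle x\xi,\xi\rangle=\tau(x\rho_\xi),\qquad \langle \xi x,\xi\rangle=\tau(x\rho'_\xi).
\]
The vector is \emph{subtracial} if both densities are at most $1$, and \emph{tracial} if both equal $1$.

Let $\cH_c(N)=(L^2N\ovt L^2N)^{\oplus\infty}$, and let $\cH_u(N)$ be the direct sum of infinitely many copies of each cyclic bimodule. An inequality between polynomials in the operators $L_x,R_y$ holds on every bimodule as soon as it holds on $\cH_u(N)$.

Given $N_\iota$-bimodules $\cH_\iota$, we denote their Hilbert space ultraproduct by $\up^{\rm Hilb}\cH_\iota$. The closed span of the vectors represented by subtracial families is denoted by $\up\cH_\iota$. It is a normal $\cN$-bimodule; see \cite{GHS19} or \cite[Section 3]{Pe26}.

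Call a completely positive map $\phi:N\to N$ \emph{admissible} if $\tau\circ\phi\le C\tau$ for some constant $C$. Such a map extends to a bounded operator on $L^2N$ whose adjoint $\phi^*$ is again admissible. The norm $\|\phi\|$, self-adjointness and compactness always refer to this operator. The Schwarz inequality gives
\begin{equation}\label{eq:schwarz}
\|\phi\|^2\le\|\phi(1)\|\,\|\phi^*(1)\|.
\end{equation}
A \emph{vector for} $\phi$ is a vector $\zeta$ in some bimodule such that $\langle x\zeta y,\zeta\rangle=\tau(\phi(x)y)$ for $x,y\in N$. One always exists, and it satisfies
\begin{equation}\label{eq:L4}
\|x\zeta y\|^2=\tau(\phi(x^*x)yy^*)\le\|\phi\|\,\|x\|_4^2\,\|y\|_4^2 .
\end{equation}
The algebra $N$ has the \emph{Haagerup property} if the identity is a pointwise $\|\cdot\|_2$-limit of compact completely positive maps with $\phi(1)\le1$ and $\tau\circ\phi\le\tau$.

The following separation argument turns estimates on subtracial vectors into operator inequalities.

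\begin{lem}\label{lem:dual}
Let $\cH\cong\cH^{\oplus\infty}$ be an $N$-bimodule, and let $X$ be a self-adjoint contraction in the von Neumann algebra generated by the two actions. Let $0<\varepsilon\le1$, and suppose $\langle X\xi,\xi\rangle\le\varepsilon^4$ for every subtracial $\xi$. Then there is $h\in N_+$ with $\tau(h)\le3\varepsilon$ and $X\le L_h+R_h$.
\end{lem}

\begin{proof}
Let $\xi$ be a unit vector. Put $\rho=\rho_\xi+\rho'_\xi$ and $q=1_{[0,\varepsilon^{-2}]}(\rho)$. Then $\tau(q^\perp)\le2\varepsilon^2$, the vector $\varepsilon q\xi q$ is subtracial, and $\|\xi-q\xi q\|^2\le\tau(q^\perp\rho)$. Hence
\[
\langle X\xi,\xi\rangle\le\varepsilon^2+2\|\xi-q\xi q\|
\le2\varepsilon+\varepsilon^{-1}\tau(q^\perp\rho)
=\langle(L_h+R_h)\xi,\xi\rangle,
\]
where $h=\varepsilon+\varepsilon^{-1}q^\perp$. This $h$ belongs to the ultraweakly compact convex set
\[
\{h\in N:\ 0\le h\le\varepsilon+\varepsilon^{-1},\ \tau(h)\le3\varepsilon\}.
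\]
Since $\cH$ has infinite multiplicity, the vector states on the algebra generated by the actions form a convex set. The minimax theorem now gives one $h$ that works for all $\xi$.
\end{proof}

\subsection{Property (T)}

A tracial von Neumann algebra $M$ has \emph{property (T)} if for every $\varepsilon>0$ there are $u_1,\dots,u_n\in\cU(M)$ and $\delta>0$ such that any tracial vector $\xi$ in an $M$-bimodule with $\max_j\|u_j\xi-\xi u_j\|\le\delta$ is within $\varepsilon$ of a central vector. All algebras with property (T) in the sense of \cite[Section 4]{Po06} satisfy this condition.

To unitaries $u_1,\dots,u_n$ we associate the operators
\begin{equation}\label{eq:theta}
\Theta=\frac1{4n}\sum_{j=1}^n\big(2+L_{u_j}R_{u_j^*}+L_{u_j^*}R_{u_j}\big),\qquad \Delta=1-\Theta .
\end{equation}
Then $0\le\Theta\le1$ and $\langle\Delta\xi,\xi\rangle=\frac1{4n}\sum_j\|u_j\xi-\xi u_j\|^2$. We also regard $\Theta$ as a map on the algebra itself.

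Let $P$ denote the projection onto the $M$-central vectors. We call $(u_j)_j$ a \emph{Kazhdan tuple} for $M$, with constant $\kappa\in(0,1)$, if $\Delta\ge\kappa(1-P)$ on every $M$-bimodule. Property (T) factors have Kazhdan tuples \cite{CoJo85}, and so do algebras generated by representations of Kazhdan groups. Kazhdan tuples pass to normal quotients. A Kazhdan tuple generates $M$: if $M_0$ is the algebra it generates, then the Jones projection in $L^2\langle M,e_{M_0}\rangle$ is $M$-central, so $M_0=M$.

The next lemma is needed only when $M$ is not a factor.

\begin{lem}\label{lem:tuple}
If $M$ has property (T), then there are central projections $z\in M$, of trace arbitrarily close to $1$, such that $Mz$ has a Kazhdan tuple. In particular, $M$ is separable.
\end{lem}

\begin{proof}
Fix $0<\varepsilon<1$, and take $u_1,\dots,u_n$ and $\delta$ from the definition of property (T), applied with $\varepsilon^2/2$. If $\xi\in\cH$ is subtracial, then so is $\xi'=\Theta^k\xi$, and $\|u_j\xi'-\xi'u_j\|^2\le2n/k$. Put $\rho=(\rho_{\xi'}+\rho'_{\xi'})/2$. The vector
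\[
2^{-1/2}\xi'\oplus2^{-1/2}\overline{\xi'}\oplus(1-\rho)^{1/2}\in\cH\oplus\overline{\cH}\oplus L^2M
\]
is tracial. We have $\|u_j\rho u_j^*-\rho\|_1\le2\|u_j\xi'-\xi'u_j\|$. By the Powers--St{\o}rmer inequality, this vector therefore commutes with the $u_j$ up to $\delta$ once $k$ is large, independently of $\xi$. For such $k$ we get $\|(\Theta^k-P)\xi\|\le\varepsilon^2$ for all subtracial $\xi$.

Lemma~\ref{lem:dual} now gives $h\in M_+$ with $\tau(h)\le3\varepsilon$ and $(\Theta^k-P)^2\le L_h+R_h$ on $\cH_u(M)$. By Dixmier's theorem there is a convex combination of unitary conjugates
\[
h'=\sum_it_iv_i^*hv_i\le\mathbb E_{\mathcal Z(M)}(h)+\tfrac1{16}.
\]
Put $\Psi=\sum_it_iL_{v_i}R_{v_i^*}$. By convexity, $\Psi^*(L_h+R_h)\Psi\le L_{h'}+R_{h'}$.

Let $z=1_{[0,1/16]}(\mathbb E_{\mathcal Z(M)}(h))$, so that $\tau(1-z)\le48\varepsilon$. On every $Mz$-bimodule we have $\|\Theta^k\Psi-P\|\le1/2$, and hence $\|\xi-P\xi\|\le2\|\xi-\Theta^k\Psi\xi\|$. The operator $\Theta^k\Psi$ is a finite average of conjugations by unitaries, and these unitaries form a Kazhdan tuple for $Mz$.
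\end{proof}

\section{Compact maps and almost idempotent averages}

In this section $N$ is a fixed tracial von Neumann algebra. An \emph{average} is a finite sum
\[
T=\sum_jt_jL_{a_j}R_{a_j^*},
\]
where $(t_j)_j$ is a probability vector, the $a_j\in N$ are contractions, and $0\le T\le1$ on every bimodule. We fix absolute constants $\theta=10^{-4}$, $\gamma=\theta/16$ and $\delta_0>0$ such that
\[
\delta_0\le\gamma/4,\qquad \delta_0+2(2\delta_0)^{1/4}\le\theta/8 .
\]

We begin with a well-known variant of the Powers--St{\o}rmer inequality.

\begin{lem}\label{lem:ps}
For $f,g\in N_+$ and a contraction $a\in N$ we have
\[
\|f^{1/2}-g^{1/2}\|_4^2\le\|f-g\|_2,\qquad
\|af^{1/2}-f^{1/2}a\|_4^4\le2\|f\|_2^2-2\tau(afa^*f).
\]
\end{lem}

\begin{proof}
Put $d=f^{1/2}-g^{1/2}$ and $s=f^{1/2}+g^{1/2}$. Then $s\ge\pm d$ and $f-g=(ds+sd)/2$, so
\[
\|d\|_4^4\le\tau(s|d|^3)=\tau\big((f-g)d|d|\big)\le\|f-g\|_2\|d\|_4^2 .
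\]
For the second inequality, take a unitary $v\in\mathbb M_2(N)$ with upper left entry $a$. Apply the first inequality to $f\oplus0$ and $v(f\oplus0)v^*$, using the unnormalized trace, and look at the upper left entry of $[v,f^{1/2}\oplus0]$.
\end{proof}

Fix an average $T$. For a self-adjoint admissible map $\phi$ with vector $\zeta$, and for $f\in N_+$, put
\begin{equation}\label{eq:m}
m(\phi,f)=\sum_jt_j\langle\phi(x_j),x_j\rangle=\langle T\xi,\xi\rangle,
\end{equation}
where $x_j=f^{1/2}a_jf^{1/2}$ and $\xi=f^{1/2}\zeta f^{1/2}$. Note that $\sum_jt_j\|x_j\|_2^2=\langle Tf,f\rangle$. Thus, when $\|f\|_2\le1$, we have
\begin{equation}\label{eq:mbounds}
m(\phi,f)\le\|\phi\|\langle Tf,f\rangle\le\|\phi\|,\qquad m(\phi,f)^2\le m(\phi^2,f).
\end{equation}
We call $\phi$ \emph{good} if it is self-adjoint and admissible, $\|\phi\|\le1$, and $m(\phi,f)\ge1-\theta$ for some $f\in N_+$ with $\|f\|_2\le1$. The weight $f$ may be concentrated on a very small projection, and it will change at each step of the iteration.

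\begin{lem}\label{lem:normalize}
Let $\psi$ be a self-adjoint admissible map with vector $\zeta$, and let $f\in N_+$ with $\|f\|_2\le1$. Suppose that $\xi=f^{1/2}\zeta f^{1/2}$ satisfies $\|\xi\|\ge1/2$ and $\|\xi-T\xi\|\le\frac\theta4\|\xi\|$. Then there is $B\in\mathbb B(L^2N)$ with $\|B\|^2\le\gamma^{-1}$ such that $B\psi B^*$ is good.
\end{lem}

\begin{proof}
Put
\[
\rho=f^{1/2}\psi(f)f^{1/2},\qquad F=(\rho+\gamma f^2+\gamma)^{1/2},\qquad b=F^{-1/2}f^{1/2},
\]
and let $B=L_bR_{b^*}$. Since $F\ge\gamma^{1/2}f$, we have $\|B\|^2\le\|b\|^4\le\gamma^{-1}$. The map $\phi=B\psi B^*$ is given by $\phi(x)=b\psi(b^*xb)b^*$. It is self-adjoint and admissible, and $b\zeta b^*$ is a vector for it.

We have $\phi(F)=F^{-1/2}\rho F^{-1/2}\le F$. As $F$ is invertible, the elements $\phi^k(1)$ are uniformly bounded. By \eqref{eq:schwarz}, so are the numbers $\|\phi^k\|=\|\phi\|^k$. Hence $\|\phi\|\le1$.

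Finally, $F^{1/2}(b\zeta b^*)F^{1/2}=\xi$ and $\|F\|_2^2\le\|\xi\|^2+2\gamma$. Therefore
\[
m\big(\phi,F/\|F\|_2\big)=\frac{\langle T\xi,\xi\rangle}{\|F\|_2^2}\ge(1-\theta/4)(1-8\gamma)\ge1-\theta .\qedhere
\]
\end{proof}

For $X\in\mathbb B(L^2N)$ define
\[
\mathcal T(X)=\sum_{i,j}t_it_j\,(L_{a_i}R_{a_j^*})\,X\,(L_{a_i}R_{a_j^*})^* .
\]
If $\psi$ is self-adjoint and admissible with vector $\zeta$, then
\[
\langle x(T\zeta)y,T\zeta\rangle=\sum_{i,j}t_it_j\,\tau\big(a_i\psi(a_i^*xa_j)a_j^*y\big)=\tau\big(\mathcal T(\psi)(x)\,y\big).
\]
So $\mathcal T(\psi)$ is self-adjoint and admissible, with vector $T\zeta$.

\begin{lem}\label{lem:step}
Suppose $\|T-T^2\|\le\delta_0$ on every bimodule. If $\phi$ is good, then there is $B\in\mathbb B(L^2N)$ with $\|B\|^2\le\gamma^{-1}$ such that $B\,\mathcal T(\phi^2)B^*$ is good.
\end{lem}

\begin{proof}
Let $f$ witness that $\phi$ is good, and put $g=T(f)$. Then $g\in N_+$ and $\|g\|_2\le1$. By \eqref{eq:mbounds} we have $\langle Tf,f\rangle\ge1-\theta$, so
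\[
\|f-g\|_2^2\le\langle(1-T)f,f\rangle\le\theta,\qquad
\langle(1-T)g,g\rangle=\langle(T^2-T^3)f,f\rangle\le\delta_0 .
\]
Lemma~\ref{lem:ps} and Jensen's inequality then give
\[
\|f^{1/2}-g^{1/2}\|_4\le\theta^{1/4},\qquad
\sum_jt_j\|[a_j,g^{1/2}]\|_4\le(2\delta_0)^{1/4}.
\]
Let $\zeta$ be a vector for $\phi^2$, and put
\[
\xi_0=f^{1/2}\zeta f^{1/2},\qquad \xi_1=g^{1/2}\zeta g^{1/2},\qquad \xi_2=g^{1/2}(T\zeta)g^{1/2}.
\]
From \eqref{eq:L4} we obtain $\|\xi_0\|,\|\xi_1\|\le1$, together with
\[
\|\xi_0-\xi_1\|\le2\theta^{1/4},\qquad \|\xi_2-T\xi_1\|\le2(2\delta_0)^{1/4}.
\]
Moreover, $\|T\xi_0\|\ge m(\phi^2,f)\ge1-2\theta$ by \eqref{eq:m} and \eqref{eq:mbounds}. It follows that $\|T\xi_1\|\ge3/4$ and $\|\xi_2\|\ge1/2$. Also,
\[
\|\xi_2-T\xi_2\|\le\|(T-T^2)\xi_1\|+\|\xi_2-T\xi_1\|\le\tfrac\theta8\le\tfrac\theta4\|\xi_2\| .
\]
Now apply Lemma~\ref{lem:normalize} to $\mathcal T(\phi^2)$ and $g$.
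\end{proof}

\begin{prop}\label{prop:compact}
Let $T$ be an average with $\|T-T^2\|\le\delta_0$ on every bimodule. Suppose some compact self-adjoint admissible map has a vector $\zeta\ne0$ with $\|\zeta-T\zeta\|\le\delta_0\|\zeta\|$. Then $\|T\|>\delta_0$ on $\cH_c(N)$.
\end{prop}

\begin{proof}
Suppose that $\|T\|\le\delta_0$ on $\cH_c(N)$. The map $\mathcal T$ is the composition of
\[
X\mapsto\sum_it_iL_{a_i}XL_{a_i}^*\qquad\text{and}\qquad X\mapsto\sum_jt_jR_{a_j^*}XR_{a_j^*}^* .
\]
Both maps are contractive for the operator norm and for the Hilbert--Schmidt norm. Under the identification of the Hilbert--Schmidt operators with the coarse bimodule, the first map is $T$. Hence $\|\mathcal T(X)\|_{\HS}\le\delta_0\|X\|_{\HS}$.

After scaling so that $\|\zeta\|=1$, Lemma~\ref{lem:normalize} with $f=1$ gives a compact good map $\phi_0$. Write $\phi_0=S_0+K_0$, where $\|S_0\|\le\gamma$ and $K_0$ is Hilbert--Schmidt.

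Given a good map $\phi_k=S_k+K_k$ with $\|S_k\|\le\gamma$, let $\phi_{k+1}=B\,\mathcal T(\phi_k^2)B^*$ be the good map from Lemma~\ref{lem:step}. Then $\phi_{k+1}=S_{k+1}+K_{k+1}$, where
\[
S_{k+1}=B\,\mathcal T(S_k^2)B^*,\qquad K_{k+1}=B\,\mathcal T(S_kK_k+K_k\phi_k)B^* .
\]
These operators satisfy
\[
\|S_{k+1}\|\le\gamma^{-1}\gamma^2=\gamma,\qquad
\|K_{k+1}\|_{\HS}\le2\gamma^{-1}\delta_0\|K_k\|_{\HS}\le\tfrac12\|K_k\|_{\HS}.
\]
Thus $\|\phi_k\|\le\gamma+2^{-k}\|K_0\|_{\HS}$ for all $k$. This is impossible, since every good map has norm at least $1-\theta$ by \eqref{eq:mbounds}.
\end{proof}

\section{Spectral gap in operator norm}

We now construct the averages to which Proposition~\ref{prop:compact} will be applied. No approximation property is used in this section.

\begin{thm}\label{thm:gap}
Let $N_\iota$ be tracial von Neumann algebras, and let $M\subset\cN$ have a Kazhdan tuple $u_1,\dots,u_n$. Let $\Theta_\iota$ be defined by \eqref{eq:theta} from unitary lifts of the $u_j$. For every $\delta>0$ there are $k\in\mathbb N$ and positive contractions $p_\iota\in N_\iota$, with $\lim\tau(p_\iota)=1$, such that the averages
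\[
T_\iota=L_{p_\iota}R_{p_\iota}\,\Theta_\iota^k\,L_{p_\iota}R_{p_\iota}
\]
satisfy $\lim\|T_\iota-T_\iota^2\|<\delta$ on $\cH_u(N_\iota)$.

If $\up\cH_c(N_\iota)$ has no nonzero $M$-central vector, then we may also arrange that $\lim\|T_\iota\|<\delta$ on $\cH_c(N_\iota)$.
\end{thm}

\begin{proof}
Let $\kappa$ be the constant of the tuple, and put $\lambda=1-\kappa$.

\emph{Step 1: a quasicentral cut-off.} On $\up\cH_u(N_\iota)$ we have $\kappa\Delta-\Delta^2\le0$. So the supremum of $\langle(\kappa\Delta_\iota-\Delta_\iota^2)\xi,\xi\rangle$ over subtracial vectors tends to $0$. By Lemma~\ref{lem:dual}, there are $h_\iota\ge0$ with $\tau(h_\iota)\to0$ and
\begin{equation}\label{eq:h1}
\kappa\Delta_\iota-\Delta_\iota^2\le L_{h_\iota}+R_{h_\iota}\quad\text{on }\cH_u(N_\iota).
\end{equation}
Under the additional hypothesis, $\kappa-\Delta\le0$ on $\up\cH_c(N_\iota)$. By the same argument we may then enlarge $h_\iota$ so that also
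\begin{equation}\label{eq:h2}
\kappa-\Delta_\iota\le L_{h_\iota}+R_{h_\iota}\quad\text{on }\cH_c(N_\iota).
\end{equation}

Choose $s_\iota>0$ with $s_\iota\to0$ and $\tau(h_\iota)\le s_\iota^2$. Choose integers $l_\iota\to\infty$ with $(2n+1)^{l_\iota}s_\iota\to0$. Suppressing $\iota$, put $e=1_{(s,\infty)}(h)$, so that $\tau(e)\le s$. Let $e_i$ be the supremum of the projections $geg^*$, where $g$ runs over the words of length at most $i$ in the $u_j^{\pm1}$. Define
\[
c=1-\frac1l\sum_{i=0}^{l-1}e_i .
\]
Then $0\le c\le1$, $ce=0$ and $\tau(1-c)\le(2n+1)^ls$. Since $u_j^{\pm1}e_iu_j^{\mp1}\le e_{i+1}$, we also have $\|[u_j,c]\|\le1/l$.

\emph{Step 2: the variational problem.} Fix integers $d\ge3$ and $k\ge1$, to be specified at the end, and put
\[
V(t)=(1-t)(1+t)^d .
\]
On $[0,1]$ we have $1-t\le V(t)\le2^d(1-t)$. Furthermore,
\begin{equation}\label{eq:V}
V'(t)=(1+t)^{d-1}\big(d-1-(d+1)t\big)\ge1\quad\text{for }0\le t\le1-\tfrac3{d+1}.
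\end{equation}
The set $\{w\in N_\iota:0\le w\le1\}$ is complete for $\|\cdot\|_1$, and on it the function
\[
\Phi(w)=\tau\big(V(\Theta^k(cwc))\big)
\]
is continuous and nonnegative. By Ekeland's variational principle \cite{Ek74}, there is a point $w$ such that $\Phi(w)\le\Phi(1)$ and $\Phi(w')\ge\Phi(w)-s\|w'-w\|_1$ for all $w'$ in this set. Put
\[
p=cwc,\qquad b=\Theta^k(p),\qquad G=\Theta^k(V'(b)).
\]
Then
\[
\tau(1-p)=\tau(1-b)\le\Phi(w)\le\Phi(1)\le2^d\tau(1-c^2)\to0 .
\]

The derivative of $\Phi$ at $w$ in a direction $v$ is $\tau(cGc\,v)$. For $0\le y\le1$ and $0<t\le1$, take $w'=(1-ty)w(1-ty)$. This is a positive contraction with $\|w'-w\|_1\le2t\tau(y)$. Letting $t\to0$, we find
\[
\tau\big(y(w\,cGc+cGc\,w)\big)\le2s\,\tau(y).
\]
As $y$ is arbitrary, $w\,cGc+cGc\,w\le2s$. Multiplying by $c$ on both sides gives the operator inequality
\begin{equation}\label{eq:EL}
pGc^2+c^2Gp\le2s .
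\end{equation}

\emph{Step 3: $p$ is almost a projection on the invariant vectors.} Let $\mathcal A$ be the \emph{norm} ultraproduct of the $N_\iota$. It acts on both sides of $\cH=\up^{\rm Hilb}\cH_u(N_\iota)$. From now on $u_j,c,p,b,G$ denote elements of $\mathcal A$. In $\mathcal A$, the element $c$ commutes with each $u_j$, and $pGc^2+c^2Gp\le0$ by \eqref{eq:EL}.

Let $\cH_0$ be the closure of $c\cH c$. It is invariant under $\Delta$, and under left and right multiplication by $c$ and by $p$. Since $c_\iota e_\iota=0$, inequality \eqref{eq:h1} gives $\kappa\Delta-\Delta^2\le0$ on $\cH_0$. Let $E$ be the projection onto $\cK=\cH_0\cap\ker\Delta$. Then
\begin{equation}\label{eq:exactgap}
\|(\Theta^k-E)|_{\cH_0}\|\le\lambda^k .
\end{equation}
The vectors in $\cK$ commute with the $u_j$. Therefore $c\cK\subset\cK$, and $\Theta^k(x)\eta=\Theta^k(x\eta)$ for $x\in\mathcal A$ and $\eta\in\cK$.

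Put $\bar p=EL_p|_{\cK}$. For $\eta\in\cK$ we have $b\eta=\Theta^k(p\eta)$, so $\|b\eta-\bar p\eta\|\le\lambda^k\|\eta\|$ by \eqref{eq:exactgap}. By induction, $\|b^i\eta-\bar p^{\,i}\eta\|\le i\lambda^k\|\eta\|$. Now $G\eta=\Theta^k(V'(b)\eta)$, and $\Theta^k$ is a contraction that fixes $\cK$. Hence there is a constant $C_d$, depending only on $d$, such that
\[
\|G\eta-V'(\bar p)\eta\|\le C_d\lambda^k\|\eta\|\qquad(\eta\in\cK).
\]
For a unit vector $\eta\in\cK$, apply this to $c^2\eta\in\cK$ and use $\operatorname{Re}\langle Gc^2\eta,p\eta\rangle\le0$. We obtain
\[
\operatorname{Re}\langle c^2\eta,V'(\bar p)\bar p\,\eta\rangle\le C_d\lambda^k .
\]

Let $t\le1-\frac3{d+1}$ lie in the spectrum of $\bar p$, and take unit vectors $\eta_i\in\cK$ with $\bar p\eta_i-t\eta_i\to0$. Since $p\le c^2$, we have $\liminf_i\|c\eta_i\|^2\ge t$. The last inequality and \eqref{eq:V} then give $t^2\le t^2V'(t)\le C_d\lambda^k$. We conclude that
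\begin{equation}\label{eq:sigma}
\|\bar p-\bar p^{\,2}\|\le\sigma:=\max\big\{\tfrac3{d+1},\,(C_d\lambda^k)^{1/2}\big\}.
\end{equation}

\emph{Step 4: conclusion.} For a unit vector $\eta\in\cK$ we have
\[
\|p\eta-\bar p\eta\|^2+\langle(p-p^2)\eta,\eta\rangle=\langle(\bar p-\bar p^{\,2})\eta,\eta\rangle\le\sigma .
\]
Thus $\|[L_p,E]\|\le\sqrt\sigma$ and $\|(L_p-L_p^2)E\|\le\sqrt\sigma$. Step 3 applies equally to the right action, so the same bounds hold for $R_p$.

Put $Q=L_pR_p$. Then $\|[Q,E]\|\le2\sqrt\sigma$ and $\|(Q-Q^2)E\|\le2\sqrt\sigma$. Comparing $EQ^2EQ$ successively with $EQ^3E$, $EQE$ and $EQ$, we get
\[
\|(QEQ)^2-QEQ\|\le8\sqrt\sigma .
\]
The range of $Q$ lies in $\cH_0$, so $T=Q\Theta^kQ$ is within $\lambda^k$ of $QEQ$. Hence
\[
\lim\|T_\iota-T_\iota^2\|=\|T-T^2\|\le8\sqrt\sigma+3\lambda^k .
\]
By \eqref{eq:sigma}, this is less than $\delta$ if we choose first $d$ and then $k$ large enough.

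Finally, suppose that \eqref{eq:h2} holds. Then $\Delta\ge\kappa$ on the closure of $c\big(\up^{\rm Hilb}\cH_c(N_\iota)\big)c$. It follows that $\lim\|T_\iota\|\le\lambda^k<\delta$ on $\cH_c(N_\iota)$.
\end{proof}

\section{From central vectors to matrix algebras}

The proposition in this section is a variant of \cite[Theorem 3.5]{Pe26}, and its proof follows the ideas of Connes and Haagerup. We give the argument because we need to keep track of supports in the relative commutant. We use the following result.

\begin{thm}[{Haagerup \cite[Theorem 4.2]{Ha85}}]\label{thm:haagerup}
For $n\in\mathbb N$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let $u_1,\dots,u_n,v_1,\dots,v_n$ be unitaries in a II$_1$ factor $N$. Suppose there is a sequence $a_i\in N$ with
\[
\sum_ia_ia_i^*=\sum_ia_i^*a_i=1\qquad\text{and}\qquad\sum_i\|u_ja_i-a_iv_j\|_2^2<\delta\quad(1\le j\le n).
\]
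Then there is $w\in\cU(N)$ with $\|u_j-wv_jw^*\|_2<\varepsilon$ for all $j$.
\end{thm}

\begin{prop}\label{prop:matrices}
Let $N_\iota$ be II$_1$ factors and let $M\subset\cN$ be a separable von Neumann subalgebra. Suppose that for every nonzero projection $r\in M'\cap\cN$ there is a nonzero $M$-central vector $\xi\in\up\cH_c(N_\iota)$ with $r\xi=\xi$. Then $M$ is matricially approximable.
\end{prop}

\begin{proof}
The left density $\rho\in L^1(\cN)$ of such a vector $\xi$ commutes with $M$. For small $t>0$, the projection $r_0=1_{[t,\infty)}(\rho)\le r$ is nonzero, and $\rho^{-1/2}r_0\xi$ is an $M$-central vector with left density $r_0$. Take a maximal family of central vectors whose left densities are pairwise orthogonal nonzero projections. Their direct sum is an $M$-central vector $\xi=(\xi_\iota)^{\cU}\in\up\cH_c(N_\iota)$ with left density $1$. Testing against bounded families shows that $\|\rho_{\xi_\iota}-1\|_1\to0$.

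Fix $u_1,\dots,u_n\in\cU(M)$, together with unitary lifts, and suppress $\iota$. View $\xi$ as a Hilbert--Schmidt operator from $L^2N\otimes\ell^2$ to $L^2N$, and put $D=\xi\xi^*$. Then
\[
\|L_{u_j}DL_{u_j}^*-D\|_1\to0,\qquad \sup_{\|x\|\le1}|\Tr(L_xD)-\tau(x)|\to0 .
\]
After a small perturbation we may assume that $D$ has finite rank and trace $1$. Write
\[
D=\int_0^\infty1_{(t,\infty)}(D)\,dt=\sum_lc_le_l,
\]
a finite sum with $c_l>0$ and with $e_l$ the distinct nonzero projections in the integral. Connes's spectral projection inequality \cite[Lemma 1.2.6]{Co76} and the Powers--St{\o}rmer inequality give
\[
\sum_lc_l\|[L_{u_j},e_l]\|_{\HS}^2\le2\|L_{u_j}DL_{u_j}^*-D\|_1^{1/2}\to0 .
\]

Let $B=\bigoplus_l\mathbb B(e_lL^2N)$, with the tracial state $\sum_lc_l\Tr$. Consider the vector $\eta=\bigoplus_lc_l^{1/2}e_l$ in the $N$-$B$ bimodule $\bigoplus_l\HS(e_lL^2N,L^2N)$. Its left functional is $x\mapsto\Tr(L_xD)$, and its right functional is the trace of $B$. The contraction $y_j=\bigoplus_le_lL_{u_j}e_l\in B$ satisfies
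\[
\|u_j\eta-\eta y_j\|^2=1-\|y_j\|_2^2=\sum_lc_l\|(1-e_l)L_{u_j}e_l\|_{\HS}^2\to0 .
\]
Choosing $v_j\in\cU(B)$ with $y_j=v_j|y_j|$, we obtain $\|u_j\eta-\eta v_j\|\to0$.

Embed $B$ unitally into $N$, preserving the trace. As $N$ is a factor, $N\otimes B^{\rm op}$ acts faithfully on $L^2N$. So we may realize $\eta$ as a sequence $(a_i)_i$ in $L^2N$, and then
\[
\sum_i\|u_ja_i-a_iv_j\|_2^2\to0,\qquad \Big\|\sum_ia_ia_i^*-1\Big\|_1\to0,\qquad \mathbb E_B\Big(\sum_ia_i^*a_i\Big)=1 .
\]
Since $(B'\cap N)'\cap N=B$, there are finitely many unitaries $w_m\in B'\cap N$ and probability weights $t_m$ such that $\sum_{m,i}t_mw_m^*a_i^*a_iw_m$ is as close to $1$ in $\|\cdot\|_1$ as we like. Replacing $(a_i)_i$ by $(t_m^{1/2}a_iw_m)_{i,m}$, we may thus assume that both $\rho=\sum_ia_ia_i^*$ and $\rho'=\sum_ia_i^*a_i$ tend to $1$ in $\|\cdot\|_1$.

Next replace $a_i$ by $\chi(\rho)a_i\chi(\rho')$, where $\chi(t)=\min\{1,t^{-1/2}\}$. This moves the sequence by at most $\|\rho-1\|_1^{1/2}+\|\rho'-1\|_1^{1/2}$ in $(L^2N)^{\oplus\infty}$, and it ensures that $\sum_ia_ia_i^*\le1$ and $\sum_ia_i^*a_i\le1$. The two deficiencies have the same trace, which tends to $0$. Given nonzero positive elements $h,h'$ of a II$_1$ factor, there is $a\ne0$ with $aa^*\le h$ and $a^*a\le h'$. By a maximality argument we can therefore add terms so that both sums equal $1$. The sum of the squared $2$-norms of the added terms tends to $0$.

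Theorem~\ref{thm:haagerup} now shows that for each $\varepsilon>0$ and $\cU$-almost every $\iota$, all the $u_{j,\iota}$ are within $\varepsilon$ of the unit ball of one finite-dimensional subalgebra of $N_\iota$. By the usual perturbation of matrix units, we may take this subalgebra to be a subfactor. Since $M$ is separable and $\cU$ is countably incomplete, a diagonal argument finishes the proof.
\end{proof}

\section{Embeddings of property (T) algebras into ultraproducts}

\subsection{Matricial approximation}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
For (1)$\implies$(2), take $\phi_\iota=\mathbb E_{A_\iota}$.

Assume (2). By Lemma~\ref{lem:tuple}, $M$ is separable, so it suffices to verify the hypothesis of Proposition~\ref{prop:matrices}. Let $r\in M'\cap\cN$ be a nonzero projection. After multiplying $r$ by a central projection from Lemma~\ref{lem:tuple}, we may assume that $Mr$ has a Kazhdan tuple. Lift $r$ to nonzero projections $r_\iota$, so that $Mr\subset r\cN r=\up r_\iota N_\iota r_\iota$.

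Put $\phi=(\phi_\iota)^{\cU}$ and $\psi_\iota=\phi_\iota^*\phi_\iota$, and let $\zeta_\iota$ be a vector for $\psi_\iota$. These vectors are subtracial. For $u\in\cU(M)$, the vector $\zeta=(\zeta_\iota)^{\cU}$ satisfies
\[
\|u\zeta-\zeta u\|^2\le2-2\|\phi(u)\|_2^2=0 .
\]
So $r\zeta r$ is $Mr$-central. The map $\phi$ is unital and subtracial, hence trace-preserving. Therefore
\[
\|r\zeta r\|^2=\|\phi(r)\|_2^2\ge\tau(r)^2>0 .
\]
Moreover, $\zeta'_\iota=r_\iota\zeta_\iota r_\iota$ is a vector for a positive multiple of the compact self-adjoint map $x\mapsto r_\iota\psi_\iota(x)r_\iota$ on $r_\iota N_\iota r_\iota$.

Suppose that $\up\cH_c(r_\iota N_\iota r_\iota)$ has no nonzero $Mr$-central vector. Apply Theorem~\ref{thm:gap} to the algebras $r_\iota N_\iota r_\iota$ with $\delta=\delta_0$. For $\cU$-almost every $\iota$, the resulting average $T_\iota$ satisfies $\|T_\iota-T_\iota^2\|\le\delta_0$ on every bimodule, and $\|T_\iota\|\le\delta_0$ on the coarse bimodule. Since $(p_\iota)^{\cU}$ is the unit of $r\cN r$ and $r\zeta r$ is central, we also have $\|T_\iota\zeta'_\iota-\zeta'_\iota\|\to0$. This contradicts Proposition~\ref{prop:compact}.

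Thus there is a nonzero $Mr$-central vector in
\[
\up\cH_c(r_\iota N_\iota r_\iota)\subset r\Big(\up\cH_c(N_\iota)\Big)r .
\]
This vector is $M$-central, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:tuple}, there is a $\|\cdot\|_2$-dense sequence $x_m=(x_{m,\iota})^{\cU}$ in $M$. Choose integers $m_\iota\to\infty$. The Haagerup property provides compact, subunital, subtracial, completely positive maps $\phi_\iota$ with $\|\phi_\iota(x_{m,\iota})-x_{m,\iota}\|_2\le1/m_\iota$ for $m\le m_\iota$. These maps satisfy condition (2) of Theorem~\ref{thm:char}.
\end{proof}

\subsection{Elementary equivalence and embeddability}

Two II$_1$ factors are elementarily equivalent exactly when they have isomorphic ultrapowers \cite{FHS14}. An inclusion $N\subset M$ is existential when the diagonal embedding of $N$ into some ultrapower extends to $M$. Passing to a further ultrapower over $\mathbb N$, we may always take the ultrafilters involved to be countably incomplete.

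\begin{proof}[Proof of Corollary~\ref{cor:ee}]
By Theorem~\ref{thm:main}, the relative commutant of a property (T) subalgebra of $N^{\cU}$ contains a II$_1$ factor of the form $\up(A_\iota'\cap N)$. On the other hand, a property (T) factor has trivial relative commutant in each of its ultrapowers. Likewise, every matrix ultraproduct whose dimensions tend to infinity contains an irreducible copy of $L(\SL_3(\mathbb Z))$, by an observation of Popa \cite[Proposition 7.8]{Pe26}. This proves the first two assertions.

If $N\subset M\subset N^{\cU}$ and $M$ has property (T), then the diagonal copy of $N$ lies in some $\up A_\iota$. So every finite subset of $N$ is approximately contained in a matrix subalgebra, and $N$ is amenable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cep}]
Let $M\subset\up N_\iota$ have property (T), where the $N_\iota$ are tracial algebras with the Haagerup property. We may assume that $\cU$ is countably incomplete. Embed each $N_\iota$ into a II$_1$ factor, and choose $\phi_\iota$ as in the proof of Theorem~\ref{thm:main}. The maps $\phi_\iota\circ\mathbb E_{N_\iota}$ satisfy condition (2) of Theorem~\ref{thm:char}. Hence $M$ embeds into a matrix ultraproduct.

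By \cite{JNVWY20} there is a separable II$_1$ factor that is not Connes embeddable. By \cite[Theorem A]{CDI23}, every separable tracial von Neumann algebra embeds into a II$_1$ factor with property (T). So there is a property (T) factor that is not Connes embeddable, and this is the required example. Finally, existentially closed factors are locally universal.
\end{proof}

\subsection{Relative commutants}

\begin{proof}[Proof of Corollary~\ref{cor:internal}]
Take $A_\iota$ from Theorem~\ref{thm:main}, and write $N_\iota=A_\iota\otimes Q_\iota$. The algebra $M$ has a Kazhdan tuple, say with constant $\kappa$, and we lift it to unitaries in $A_\iota$.

The main theorem of \cite{ALT26} states that if a finite tuple of unitaries in a matrix ultraproduct has spectral gap off its commutant, then this commutant is an ultraproduct of unital $*$-subalgebras. Thus $M'\cap\up A_\iota=\up C_\iota$ for some $C_\iota\subset A_\iota$. Put $B_\iota=C_\iota'\cap A_\iota$. Then $M\subset\up B_\iota$ and $B_\iota'\cap N_\iota=C_\iota\otimes Q_\iota$. It remains to show that $M'\cap\cN\subset\up(C_\iota\otimes Q_\iota)$.

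Fix $k$, and consider $\Psi_\iota=\Theta_\iota^k-\mathbb E_{C_\iota}$ as a map from $A_\iota$ to $L^2A_\iota$. Then $\lim\|\Psi_\iota\|_{\infty\to2}\le(1-\kappa)^k$. Write a contraction in $N_\iota$ as $\sum_iy_i\otimes q_i$, with the $q_i$ orthonormal in $L^2Q_\iota$. Then $\sum_iy_i^*y_i\le1$ and $\sum_iy_iy_i^*\le1$. The noncommutative little Grothendieck inequality \cite[Appendix]{Ha85b} gives
\[
\sum_i\|\Psi_\iota(y_i)\|_2^2\le\|\Psi_\iota\|_{\infty\to2}^2\Big(\Big\|\sum_iy_i^*y_i\Big\|+\Big\|\sum_iy_iy_i^*\Big\|\Big)\le2\|\Psi_\iota\|_{\infty\to2}^2 .
\]
A contraction $y\in M'\cap\cN$ is fixed by $\Theta$, so it is within $\sqrt2(1-\kappa)^k$ of $\up(C_\iota\otimes Q_\iota)$ in $\|\cdot\|_2$. Now let $k\to\infty$.
\end{proof}

\subsection{Malleable deformations and factoriality}

In the terminology of \cite{Pe26}, a II$_1$ factor $N$ has a weakly coarse malleable deformation if there are a II$_1$ factor $\tilde N\supset N$ and an automorphism $\alpha$ in the identity component of $\operatorname{Aut}(\tilde N)$ such that the $N$-bimodules $L^2\tilde N\ominus L^2N$ and $L^2\tilde N_\alpha$ are weakly contained in the coarse bimodule. For such $N$, \cite[Theorem 7.5]{Pe26} shows that property (T) subfactors of $N^{\cU}$ with factorial relative commutant are matricially approximable. In contrast with Theorem~\ref{thm:main}, factoriality cannot be dropped from that statement.

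\begin{examp}\label{ex:malleable}
Let $M$ be a property (T) II$_1$ factor and let $D=L^\infty[0,1]$. Let $s_1,s_2$ be free standard semicircular elements, and put
\[
N=(M\ovt D)*W^*(s_1)\ \subset\ \tilde N=\big((M*M)\ovt D\big)*W^*(s_1,s_2).
\]
Let $\sigma_t$ be the automorphism of $(M*M)\ovt D$ that flips the two copies of $M$ over $[0,t]$ and is trivial over $(t,1]$. Let $\beta_t$ rotate $(s_1,s_2)$ through the angle $\pi t/2$. Then $\alpha_t=\sigma_t*\beta_t$ is a continuous path in $\operatorname{Aut}(\tilde N)$ starting at the identity, and $\tilde N=N*_D\alpha_1(N)$.

Both $L^2\tilde N\ominus L^2N$ and $L^2\tilde N_{\alpha_1}$ are therefore induced from $D$-bimodules. Since $D$ is amenable, they are weakly contained in the coarse bimodule. So $N$ has a weakly coarse malleable deformation. However, $M\subset N\subset N^{\cU}$ is not matricially approximable. Otherwise the maps $\mathbb E_M\circ\mathbb E_{A_\iota}$ would converge to the identity on $M$, and $M$ would be amenable.
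\end{examp}

\end{document}
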